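# The exact cost of stability: Neyman–Pearson and Hájek–Le Cam theorems for differential privacy and sensitivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, with sharp constants, how much accuracy a stable statistical procedure must lose. Under $\mu$-Gaussian differential privacy we find the optimal power for testing any two distributions, up to an error $O(\mu)$ that is uniform in the distributions and the sample size. We also find the local asymptotic minimax risk in every regular parametric model, and the exact minimax constants for high-dimensional Gaussian means and for Sobolev regression. The same method shows that the Hellinger–Kantorovich curve of Jaffe, Yang, García Trillos and Sen is the local minimax Pareto front for mean squared error and sensitivity among all locally Lipschitz estimators.

## 1. Introduction

Jaffe, Yang, García Trillos and Sen [1] ask for the exact constants in the tradeoff between accuracy and stability. They measure instability by
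$$\operatorname{Sen}(T)=E\sum_i|D_{x_i}T|^2,$$
partly as a proxy for privacy. Their Hellinger–Kantorovich (HK) Cramér–Rao bound covers estimators that are unbiased, or whose bias has asymptotically vanishing derivative. They attain it in distribution and in probability, but not in risk.

We solve their problem without any restriction on the bias. We then solve the corresponding problem for differential privacy itself. To our knowledge, the best previous results in the central model of privacy are the following.

- **Testing.** Canonne, Kamath, McMillan, Smith and Ullman [2] found the sample complexity of simple hypotheses up to constant factors, using a noisy version of Huber's clipped likelihood ratio test [3]. Chen, Pasupathy and Awan [4] match the nonprivate efficiency when privacy is asymptotically free, and single out a private Neyman–Pearson lemma as unresolved. Jacobsen et al. [5] find the exact Kullback–Leibler growth rate for fixed hypotheses under pure privacy.
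- **Parametric estimation.** Smith [6] showed that a fixed privacy level is asymptotically free. When it is not free, McMillan, Smith and Ullman [7] found local minimax rates for one-parameter exponential families. Nikolov and Tang [8] proved that Gaussian noise is optimal up to constant factors among unbiased mean estimators. A general efficiency theory with exact constants was known in the local model of privacy (Steinberger [9]).
- **High dimensions and regression.** Minimax rates are known [10, 11], but not the constants. Asymptotic optimality of Gaussian noise is known within the class of additive mechanisms [12].

Our main tool is a pair of inequalities (Proposition 5). They say that every private procedure is at least as noisy as the Gaussian mechanism applied to its own Hájek projection, with an error that vanishes as $\mu\to0$.

## 2. Results

Write $\Phi,\varphi$ for the standard normal distribution function and density, and $Z$ for a standard normal variable or vector. Write $Pf=\int f\,dP$, and $\mathbb P_n$ for the empirical measure of i.i.d. observations. The variance of a vector is the trace of its covariance, and $|\cdot|$ is the Euclidean or Frobenius norm. The symbol $[t]_a^b$ denotes $t$ clipped to $[a,b]$.

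Two datasets in $\mathcal X^n$ are *neighbors* if they differ in one entry. Let a randomized statistic have law $K_x$ on input $x$. It is **$\mu$-GDP** [13] if, for all neighbors $x,x'$ and events $A$,
$$K_{x'}(A)\le\Phi\big(\Phi^{-1}(K_x(A))+\mu\big).$$
It is **$\mu^2/2$-zCDP** [14] if, for all neighbors, the Rényi divergences satisfy $D_t(K_x\|K_{x'})\le t\mu^2/2$ for all $t>1$.

We use these standard facts [13]. The first property implies the second, and both survive post-processing. Adding $Z$ to a statistic that changes by at most $\mu$ between neighbors is $\mu$-GDP. An adaptive composition of $\mu_1$-GDP and $\mu_2$-GDP procedures is $\sqrt{\mu_1^2+\mu_2^2}$-GDP.

For bounded $\psi:\mathcal X\to\mathbb R^r$, define the following variant of the norm in [8]:
$$\gamma(\psi)^2=\min\{\operatorname{tr}\Sigma:\ (\psi(y)-\psi(y'))(\psi(y)-\psi(y'))^\top\preceq\Sigma\ \text{ for all }y,y'\}.$$
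For $r=1$, $\gamma(\psi)=\sup\psi-\inf\psi$. For every admissible $\Sigma$, the mechanism $\mathbb P_n\psi+\Sigma^{1/2}Z/(n\mu)$ is $\mu$-GDP. With the best $\Sigma$, its variance is
$$\mathcal E_P(\psi)=\frac{\operatorname{Var}_P\psi}{n}+\frac{\gamma(\psi)^2}{n^2\mu^2}.$$

### Testing

Let $P\ne Q$ be arbitrary distributions, with densities $p,q$ with respect to a common measure. There exist $0\le a\le1\le b$ with
$$\int(q-bp)_+=\int(ap-q)_+=\frac{b-a}{n\mu^2}.\tag{1}$$
With $q/p=\infty$ where $p=0$, put
$$s=[q/p]_a^b-1,\qquad W=\sum_{i=1}^n s(X_i)+\frac{b-a}{\mu}Z,\qquad \Delta^2=nPs^2+\frac{(b-a)^2}{\mu^2}.$$

**Theorem 1 (private Neyman–Pearson lemma).** Fix $\alpha\in(0,1)$ and let $z=\Phi^{-1}(\alpha)$. Let $\mathrm{Pow}^*$ be the supremum of the powers of level-$\alpha$, $\mu$-GDP tests of $P^n$ against $Q^n$. Let $\mathrm{Pow}_W$ be the power of the size-$\alpha$ test that rejects for large $W$. There is a constant $C_\alpha$ such that, for all $P,Q,n,\mu$,
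$$\Phi(z+\Delta)-C_\alpha\mu\le \mathrm{Pow}_W\le \mathrm{Pow}^*\le\Phi(z+\Delta)+C_\alpha\mu .$$
Consequently, as $\mu\to0$, the sample size needed for a fixed power $\alpha'\in(\alpha,1)$ is $(1+O(\mu))n_0$, uniformly in $P,Q$. Here $n_0$ is the real value of $n$ for which $\Delta=\Phi^{-1}(\alpha')-z$.

The order $\mu$ of the error is sharp. Take $P=\delta_0$, $Q=(\delta_0+\delta_1)/2$, $\alpha=1/2$ and $\mu=2/n$, so that $\Delta=1$. The best test rejects with probability $\Phi(\mu\sum X_i)$, and its power is $\Phi(1)-\mu\varphi(1)/4+o(\mu)$.

### Efficient private estimation

Let $\Theta\subset\mathbb R^k$ be open and let $\theta\mapsto P_\theta$ be injective. Let $g:\Theta\to\mathbb R^r$ be $C^1$, with $Dg\neq0$ everywhere. Write $\dot P_\theta\psi$ for the derivative of $\theta\mapsto P_\theta\psi$ with $\psi$ held fixed.

Call the model *regular* if $\theta\mapsto\sqrt{p_\theta}$ is $C^1$ in $L^2$ and the Fisher information $I(\theta)$ is nonsingular. For any sequence $\mu=\mu_n$ with $n\mu_n\to\infty$, define
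$$\varepsilon_n^2=\frac1n+\frac1{n^2\mu_n^2},\qquad v_n(\theta)=\inf\{\mathcal E_{P_\theta}(\psi):\ \psi\text{ bounded},\ \dot P_\theta\psi=Dg(\theta)\}.$$
Let $B_n$ be the ball about $\theta_0\in\Theta$ of any radius $\delta_n$ with $\varepsilon_n\ll\delta_n\ll1$.

**Theorem 2 (private Hájek–Le Cam theorem).** In a regular model the following hold.

(a) Every sequence of $\mu_n^2/2$-zCDP estimators satisfies
$$\liminf_n\ \sup_{\theta\in B_n}\frac{E_\theta|T_n-g(\theta)|^2}{v_n(\theta_0)}\ge1 .$$

(b) If $r=1$ and $\mathsf L\ge0$ is nondecreasing, every sequence of $\mu_n$-GDP estimators satisfies
$$\liminf_n\ \sup_{\theta\in B_n}E_\theta\,\mathsf L\Big(\frac{|T_n-g(\theta)|}{\sqrt{v_n(\theta_0)}}\Big)\ge E\,\mathsf L(|Z|).$$

(c) There is a single sequence of $\mu_n$-GDP estimators with $E_\theta|T_n-g(\theta)|^2/v_n(\theta)\to1$ locally uniformly in $\theta$. If $r=1$, it also satisfies $(T_n-g(\theta))/\sqrt{v_n(\theta)}\Rightarrow N(0,1)$ locally uniformly.

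When $n\mu_n^2\to\infty$, this is the classical efficiency bound. The new regime is $\mu_n=O(n^{-1/2})$, where privacy has a first-order cost.

For $k=r=1$, $g(\theta)=\theta$ and score $\dot\ell$, the bound is explicit:
$$\frac1{v_n}=nE\big(\dot\ell\,[\dot\ell]_a^b\big),\qquad\text{where }\ E(\dot\ell-b)_+=E(a-\dot\ell)_+=\frac{b-a}{n\mu^2}.\tag{2}$$
The efficient influence function is therefore Hampel's optimal bounded one [15]. For $N(\theta,1)$,
$$v_n=\frac1{n(2\Phi(c)-1)},\qquad\text{where }\ \frac{2\varphi(c)}c-2\Phi(-c)=\frac4{n\mu^2}.$$
This is Huber's equation [16] for a sample to which $4/\mu^2$ outliers have been added.

### The variance–sensitivity front

Now drop regularity. Assume that each $P_\theta$ has a Lebesgue density on $\mathbb R^d$, and that $\theta\mapsto P_\theta f$ is $C^1$ for every $f\in C_c^\infty$. Fix $\lambda\in(0,1)$, and let $\mathcal H_\theta$ be the completion of $C_c^\infty$ under
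$$\|f\|_\theta^2=\lambda\operatorname{Var}_\theta f+(1-\lambda)P_\theta|\nabla f|^2.$$
Assume that the $k$ components of $\dot P_\theta$ are bounded functionals on $\mathcal H_\theta$. Let $\phi_\theta$ be the vector of their Riesz representatives, and assume that its Gram matrix $I_\lambda(\theta)$ is nonsingular and continuous. These are the HK score and HK information of [1], defined here without any smoothness of the score. Put
$$\psi^*_\theta=Dg(\theta)I_\lambda(\theta)^{-1}\phi_\theta,\qquad V_\lambda(\theta)=\operatorname{Var}_\theta\psi_\theta^*,\qquad S_\lambda(\theta)=P_\theta|D\psi^*_\theta|^2 .$$

**Theorem 3.** Define $B_n$ as above, with $\varepsilon_n=n^{-1/2}$. Every sequence of locally Lipschitz estimators satisfies
$$\liminf_n\ \sup_{\theta\in B_n}n\big\{\lambda E_\theta|T_n-g(\theta)|^2+(1-\lambda)\operatorname{Sen}_\theta(T_n)\big\}\ge\lambda V_\lambda(\theta_0)+(1-\lambda)S_\lambda(\theta_0).$$
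There is a single sequence of Lipschitz estimators for which, locally uniformly,
$$nE_\theta|T_n-g(\theta)|^2\to V_\lambda(\theta),\qquad n\operatorname{Sen}_\theta(T_n)\to S_\lambda(\theta).$$

### High dimensions and nonparametric regression

**Theorem 4.** The following asymptotics for the minimax squared $\ell^2$ or $L^2$ risk hold under both $\mu$-GDP and $\mu^2/2$-zCDP.

(a) Consider $N(\theta,I_d)$ with $\theta\in[-1,1]^d$. If $n,d\to\infty$, $\sqrt d=o(n\mu)$ and $\mu\to0$, the minimax risk is
$$(1+o(1))\Big(\frac dn+\frac{4d^2}{n^2\mu^2}\Big).$$

(b) Suppose instead that neighbors differ by replacing one record with a blank $\bot$. Then (a) holds with $4$ replaced by $1$, and without the assumption $\mu\to0$.

(c) (Private Pinsker constant.) Observe $n$ copies of $(X,Y)$, where $Y=f(X)+Z$ and $X$ is uniform on $[0,1]$ and independent of $Z$. Let $f=\sum\theta_je_j$ in the trigonometric basis, subject to $\sum\kappa_j^2\theta_j^2\le L^2$. Here $\kappa_1=1$, $\kappa_{2j}=\kappa_{2j+1}=(2j)^\beta$, and $\beta\ge1$ is an integer. If $n^{-1}\ll\mu\ll n^{-\beta/(2\beta+1)}$, the minimax risk is $(1+o(1))R$, where
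$$R=\big((\beta+1)L^2\big)^{\frac1{\beta+1}}\Big(\frac{2\pi\beta}{(\beta+1)n^2\mu^2}\Big)^{\frac\beta{\beta+1}}.$$

The range in (c) is the one in which privacy changes the rate. We do not obtain sharp constants for pure differential privacy. Theorems 1 and 4(a) give them only as $\mu\to0$.

## 3. Two projection inequalities

Let $T$ be a bounded randomized statistic, let $F(x)=E[T\mid X=x]$, and let $X\sim P^n$. Write $x^{i\to y}$ for $x$ with entry $i$ replaced by $y$. For every $y\in\mathcal X$, define
$$h_i(y)=EF(X^{i\to y})-ET,\qquad \psi(y)=\sum_{i=1}^nh_i(y).$$
The variables $h_i(X_i)$ are mutually orthogonal projections of $F-ET$. Hence
$$\frac1n\operatorname{Var}_P\psi\le\sum_i\operatorname{Var}_Ph_i\le\operatorname{Var}F\le \operatorname{Var}T.\tag{3}$$
If $\theta\mapsto P_\theta$ is $C^1$ in total variation, then $\chi(\theta)=E_\theta T$ is $C^1$. The product rule gives
$$D\chi(\theta)=\dot P_\theta\psi,\qquad\text{with $\psi$ computed at $P=P_\theta$.}\tag{4}$$

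Let $U=\varphi\circ\Phi^{-1}$, with $U(0)=U(1)=0$. Then $U'(\Phi(u))=-u$ and $U''=-1/U$.

**Proposition 5.** For every $P$, every $n$ and every output dimension:

(a) If $T\in\{0,1\}$ is $\mu$-GDP, then $\sqrt{\mathcal E_P(\psi)}\le U(ET)+\mu/4$.

(b) If $T$ is $\mu^2/2$-zCDP and $\mu\le1$, then $\mathcal E_P(\psi)\le(1+C\mu)\operatorname{Var}T$, where $C$ is an absolute constant.

Part (a) is modeled on the reverse form of Bobkov's Gaussian isoperimetric inequality [17]. Part (b) sharpens the Hammersley–Chapman–Robbins argument of [8].

*Proof of (a).* If $F$ takes the value $0$ or $1$, privacy forces it to be constant, and the claim is trivial. Assume therefore that $0<F<1$.

Put $\bar U=U+\mu/4$. Call an interval $J\subset(0,1)$ *short* if $\Phi^{-1}(J)$ has length at most $\mu$. Since $|\varphi'|\le\varphi(1)<1/4$, a short interval satisfies
$$\sup_JU\le\inf_J\bar U,\qquad |J|\le\mu\inf_J\bar U.\tag{5}$$
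If a random variable $G$ takes values in a short interval $J$, Taylor's formula gives
$$\bar U(EG)-E\bar U(G)\ge\frac{\operatorname{Var}G}{2\sup_JU}.$$
Multiply by $\bar U(EG)+E\bar U(G)$, which is at least $2\sup_JU$. This yields
$$\operatorname{Var}G+(E\bar U(G))^2\le\bar U(EG)^2.\tag{6}$$

Let $M_i(x_1,\dots,x_i)$ be $F$ averaged over its last $n-i$ arguments, and let $u_i=E\bar U(M_i)$. The map $t\mapsto\Phi(\Phi^{-1}(t)+\mu)$ is concave, so averaging preserves the GDP inequality. Thus $y\mapsto M_i(x_{<i},y)$ takes values in a short interval. By (6), the vector
$$\Big(M_i(x_{<i},\cdot)-M_{i-1}(x_{<i}),\ \int\bar U(M_i(x_{<i},y))\,dP(y)\Big)\in L^2(P)\oplus\mathbb R$$
has norm at most $\bar U(M_{i-1}(x_{<i}))$. Its average over $x_{<i}$ is $(h_i,u_i)$. Convexity of the norm gives $\operatorname{Var}_Ph_i+u_i^2\le u_{i-1}^2$. Summing over $i$,
$$\sum_i\operatorname{Var}_Ph_i+(E\bar U(F))^2\le\bar U(ET)^2.\tag{7}$$

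For fixed $x$ and $i$, the values $F(x^{i\to y})$ lie in a short interval containing $F(x)$. By (5),
$$|F(x^{i\to y})-F(x^{i\to y'})|\le\mu\bar U(F(x)).$$
Averaging over $x$ and summing over $i$ gives $\gamma(\psi)\le n\mu E\bar U(F)$. Combine this with (3) and (7). ∎

*Proof of (b).* Let $f_1,f_2,f_3$ be the output densities on the inputs $x^{i\to y}$, $x^{i\to y'}$ and $x$. These laws are mutually absolutely continuous. We claim that
$$\int\frac{(f_1-f_2)^2}{f_3}\le\bar\mu^2:=\mu^2(1+C\mu).\tag{8}$$

Put $A=f_1/f_2$ and $B=f_2/f_3$, and take expectations under $f_2$. The Rényi bounds in both directions give $EA^t\le e^{t(t-1)\mu^2/2}$ for $t\ge1$ and for $t\le0$. Taking $t=\pm5/\mu$ shows that $Ee^{5|\log A|/\mu}$ is bounded by an absolute constant. Also
$$(A-1)^4\le(\log A)^4e^{4|\log A|}\le24\mu^4e^{5|\log A|/\mu},$$
so $E(A-1)^4=O(\mu^4)$. Since $EB\ge1$ and $EB^2\le e^{3\mu^2}$, we have $E(B-1)^2=O(\mu^2)$. By Cauchy–Schwarz, the left side of (8) is
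$$E(A-1)^2+E\big[(A-1)^2(B-1)\big]\le e^{\mu^2}-1+O(\mu^3).$$
This proves the claim.

Let $\Gamma(x)=\operatorname{Cov}(T\mid X=x)$. For any vector $c$, (8) gives
$$\big|c\cdot(F(x^{i\to y})-F(x^{i\to y'}))\big|=\Big|\int c\cdot(t-F(x))\,(f_1-f_2)(t)\Big|\le\bar\mu\sqrt{c^\top\Gamma(x)c}.$$
Average over $x$ and sum over $i$. This shows that $n^2\bar\mu^2E\Gamma(X)$ is admissible in the definition of $\gamma(\psi)$. Now use (3) and $\operatorname{Var}T=\operatorname{Var}F+\operatorname{tr}E\Gamma(X)$. ∎

We will integrate (a) along curves as follows. Suppose a differentiable function $m$ with values in $[0,1]$ satisfies $m'\le U(m)+\eta$. Concavity gives $U(m)\le\varphi(u)-u(m-\Phi(u))$, and therefore
$$\frac d{du}\Big[e^{u^2/2}\big(m(u)-\Phi(u)\big)\Big]\le\eta\, e^{u^2/2}.\tag{9}$$

## 4. Proof of Theorem 1

**The clipping levels.** For $a\in[0,1]$, let $\tau=\int(ap-q)_+$ and $b=a+n\mu^2\tau$. The quantity $\int(q-bp)_+-\tau$ is continuous in $a$. It equals $1$ at $a=0$ and is nonpositive at $a=1$. A zero gives (1).

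Put $\nu=(q-bp)_+-(ap-q)_+$. Its positive and negative parts both have mass $\tau$, and
$$q-p=sp+\nu.\tag{10}$$
Hence $Ps=0$, which forces $b\ge1$. Also $b>a$, since otherwise $a=b=1$ and $\tau=0$, so that $P=Q$.

We have $s(q-p)\ge0$ and $\int s\nu=\tau(b-a)$. It follows that
$$n\int|s|\,|q-p|=nQs=\Delta^2,\qquad \|s\|_\infty\le b-a\le\mu\Delta,\qquad n\mu\tau=\frac{b-a}\mu\le\Delta .\tag{11}$$

By (10) and Cauchy–Schwarz, every bounded $\psi$ satisfies
$$(Q-P)\psi\le\sqrt{Ps^2\operatorname{Var}_P\psi}+\tau\gamma(\psi)\le\Delta\sqrt{\mathcal E_P(\psi)},$$
with equality at $\psi=s$. Thus, over bounded nonconstant $\psi$,
$$\Delta=\sup_\psi\frac{Q\psi-P\psi}{\sqrt{\mathcal E_P(\psi)}}.\tag{12}$$
The same calculation, with $\dot\ell p$ in place of $q-p$, $s=[\dot\ell]_a^b$ and $a$ ranging over $(-\infty,0]$, proves (2).

**Upper bound on the power.** Take any level-$\alpha$, $\mu$-GDP test. Let $m(t)$ be its rejection probability under $P_t^n$, where $P_t=(1-t)P+tQ$. Let $\psi$ be its projection at $P_t$. Since $P_t\psi=0$, we have $\|\psi\|_\infty\le\gamma(\psi)$. By (4), (10) and (11),
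$$\begin{aligned}m'(t)=(Q-P)\psi&=P_t(s\psi)-t\int s\psi\,(q-p)+\int\psi\nu\\&\le\sqrt{P_ts^2\operatorname{Var}_{P_t}\psi}+(\Delta^2/n+\tau)\gamma(\psi)\\&\le\sqrt{nP_ts^2+(\mu\Delta^2+n\mu\tau)^2}\ \sqrt{\mathcal E_{P_t}(\psi)}.\end{aligned}$$
By (11), $nP_ts^2\le nPs^2+\mu\Delta^3$. The first radicand in the last line is thus at most $\Delta^2+3\mu\Delta^3+\mu^2\Delta^4$. With $\Delta'=\Delta+\tfrac32\mu\Delta^2$, Proposition 5(a) gives
$$m'\le\Delta'\big(U(m)+\mu/4\big),\qquad m(0)\le\Phi(z).$$
Apply (9) in the variable $u=z+t\Delta'$. With $u_1=z+\Delta'$,
$$m(1)\le\Phi(u_1)+\frac\mu4e^{-u_1^2/2}\int_z^{u_1}e^{u^2/2}\,du.$$
The last term is $O_\alpha(\mu)$, uniformly over $u_1\ge z$. Moreover, uniformly in $\Delta$,
$$\Phi(u_1)-\Phi(z+\Delta)\le\tfrac32\mu\Delta^2\sup_{u\ge z+\Delta}\varphi(u)=O_\alpha(\mu).$$

**The power of $W$.** The statistic $W$ is $\mu$-GDP. By enlarging $C_\alpha$, we may assume that $\mu$ is small in terms of $\alpha$.

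Under $P$, $W$ has mean $0$ and variance $\Delta^2$. By (11), under $Q$ it has mean $\Delta^2$ and variance $\Delta^2(1+\vartheta)$ with $|\vartheta|\le2\mu\Delta$. Under either law, the centered summands are bounded by $b-a$, and the standard deviation of $W$ is at least $(b-a)/\mu$. Split the Gaussian term into many small independent pieces and apply the Berry–Esseen theorem. It shows that $W$ is within Kolmogorov distance $\mu$ of the normal law with the same mean and variance.

The critical value is therefore $-z'\Delta$ with $z'=z+O_\alpha(\mu)$, and
$$\mathrm{Pow}_W\ge\Phi\Big(\frac{z'+\Delta}{\sqrt{1+\vartheta}}\Big)-\mu.$$
If $\mu\Delta\le1/4$, replacing $\vartheta$ by $0$ changes the right side by at most
$$2\mu\Delta\,|z'+\Delta|\,e^{-(z'+\Delta)^2/3}=O_\alpha(\mu).$$
If $\mu\Delta>1/4$, the argument of $\Phi$ is at least $(\Delta/2)/\sqrt{6\mu\Delta}\ge1/(10\mu)$, so the power is $1-O(\mu)$. In both cases the required bound follows.

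**Sample size.** Regard $n$ as a real variable. By (12), $\Delta/\sqrt n$ is nondecreasing, $\Delta/n$ is nonincreasing, and $\Delta\le n\mu$. So $n_0$ exists, is unique, and satisfies $1=O(\mu n_0)$, which accounts for rounding.

For $n\ge(1+C\mu)n_0$, $\Delta$ is at least $\sqrt{1+C\mu}$ times its target value. For $n\le(1-C\mu)n_0$, it is at most $\sqrt{1-C\mu}$ times that value. If $C=C(\alpha,\alpha')$ is large and $\mu$ is small, these gaps exceed the errors in the power bounds. ∎

## 5. Proofs of Theorems 2 and 3

We treat the two settings together.

- In the *private setting*, $\mathcal F$ is the space of bounded measurable functions and $\lambda_n=1/(n\varepsilon_n^2)$. For $\lambda\in[0,1]$, let $N_{\theta,\lambda}(\psi)=\lambda\operatorname{Var}_\theta\psi+(1-\lambda)\gamma(\psi)^2$. Then $\mathcal E_{P_\theta}=\varepsilon_n^2N_{\theta,\lambda_n}$.
- In the *HK setting*, $\mathcal F=C_c^\infty$, $\lambda_n=\lambda$ is fixed, and $N_{\theta,\lambda}(\psi)=\|\psi\|_\theta^2$.

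For $A\in\mathbb R^{r\times k}$, let
$$w(\theta,\lambda,A)=\inf\{N_{\theta,\lambda}(\psi):\ \psi\in\mathcal F^r,\ \dot P_\theta\psi=A\}.$$

**Lemma 6.** The function $w$ is jointly continuous, and $\sqrt w$ is a norm in $A$.

*Proof.* In both settings, $\dot P_\theta:\mathcal F\to\mathbb R^{1\times k}$ is onto, because the information matrix is nonsingular.

In the HK setting, if $\dot P_\theta\psi=A$, orthogonality gives
$$\|\psi\|_\theta^2=\operatorname{tr}(AI_\lambda^{-1}A^\top)+\|\psi-AI_\lambda^{-1}\phi_\theta\|_\theta^2.\tag{13}$$
By density and surjectivity, $w=\operatorname{tr}(AI_\lambda(\theta)^{-1}A^\top)$, which proves the lemma. In particular, $w(\theta,\lambda,Dg(\theta))=\lambda V_\lambda(\theta)+(1-\lambda)S_\lambda(\theta)$.

In the private setting, $\gamma$ is a seminorm, because $(u+v)(u+v)^\top\preceq uu^\top/t+vv^\top/(1-t)$ for $0<t<1$. So $\sqrt w$ is a quotient seminorm. Since $\gamma(\psi)^2\ge\operatorname{Var}_\theta\psi$ and bounded functions are dense in $L^2$,
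$$w(\theta,\lambda,A)\ge w(\theta,1,A)=\operatorname{tr}(AI(\theta)^{-1}A^\top).$$
This gives positivity, and lower semicontinuity at $\lambda=1$.

Near any parameter value there is a fixed $u\in\mathcal F^k$ with $\dot P_\theta u$ invertible. The choice $\psi=A(\dot P_\theta u)^{-1}u$ shows that $\sqrt w\le C|A|$, locally uniformly. Hence, for every $\psi$,
$$\sqrt{w(\theta,\lambda,A)}\le\sqrt{N_{\theta,\lambda}(\psi)}+C|\dot P_\theta\psi-A|.\tag{14}$$
Applying (14) with a fixed near-minimizer gives upper semicontinuity.

Finally, let $(\theta_j,\lambda_j,A_j)\to(\theta,\lambda,A)$ with $\lambda<1$. Near-minimizers $\psi_j$ have bounded $\gamma(\psi_j)$, so they are uniformly bounded after subtracting constants. A regular model is $C^1$ in total variation. Thus $\dot P_\theta\psi_j\to A$ and $N_{\theta,\lambda}(\psi_j)-N_{\theta_j,\lambda_j}(\psi_j)\to0$. Now (14) gives lower semicontinuity. ∎

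By homogeneity, an $o(1)$ change in $(\theta,\lambda)$ within a compact set changes $w$ by a factor $1+o(1)$, uniformly in $A$.

### 5.1 Quadratic lower bounds

We use the integration by parts behind the van Trees inequality [18]. Let $\Pi=\zeta^2$ be a probability density, with $\zeta$ smooth and supported in the unit ball. Let $\Pi_n$ be its rescaling to $B_n$. Let $\mathcal R(\theta)$ denote the mean squared error in the private setting, and the expression in braces in Theorem 3 in the HK setting.

We first reduce to estimators that satisfy, uniformly on $B_n$,
$$\mathcal R(\theta)\ge c\,|\chi(\theta)-g(\theta)|^2+(1-o(1))\,\varepsilon_n^2\,w(\theta_0,\lambda_n,D\chi(\theta)),\tag{15}$$
where $c>0$ is a constant.

*Private setting.* Project $T$ onto a ball containing $g(B_n)$. This makes it bounded, preserves privacy, and does not increase the risk on $B_n$. If $\mu_n\le n^{-1/4}$, then (15) follows from Proposition 5(b), (4) and Lemma 6. Otherwise $\lambda_n\ge1-n^{-1/2}$, and it follows from (3), (4) and Lemma 6.

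*HK setting.* We may assume that $\int\mathcal R\,\Pi_n<\infty$. Then $T$ and $DT$ lie in $L^2(\bar P)$, where $\bar P=\int P_\theta^n\,\Pi_n(\theta)\,d\theta$ has a Lebesgue density. Cutting off and mollifying approximates both in $L^2(\bar P)$. Indeed, after the cutoff the mollified gradients are bounded and converge almost everywhere. A smooth compactly supported function is in turn a $C^1$ limit of finite sums of products $\prod_if_i(x_i)$ with $f_i\in C_c^\infty$.

It therefore suffices to bound the Bayes risk of estimators whose components are such sums. For them, (3) and (4) are immediate, and Jensen's inequality gives
$$\operatorname{Sen}_\theta(T)\ge\sum_iP_\theta|Dh_i|^2\ge P_\theta|D\psi|^2/n.$$
With Lemma 6, this proves (15).

Now consider any subsequence along which $\int\mathcal R\,\Pi_n=O(\varepsilon_n^2)$. Integration by parts, Cauchy–Schwarz and (15) give
$$\Big|\int(D\chi-Dg)\,\Pi_n\Big|\le\frac C{\delta_n}\Big(\int|\chi-g|^2\,\Pi_n\Big)^{1/2}=O(\varepsilon_n/\delta_n)\to0.$$
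So $\int D\chi\,\Pi_n\to Dg(\theta_0)$. Integrating (15) and using convexity of $w$ in $A$,
$$\int\mathcal R\,\Pi_n\ge(1-o(1))\,\varepsilon_n^2\,w(\theta_0,\lambda_n,Dg(\theta_0)).$$
This proves Theorem 2(a) and the lower bound in Theorem 3. ∎

### 5.2 General losses

By approximation from below, assume that $\mathsf L$ is bounded and Lipschitz. Pass to a subsequence along which $\lambda_n\to\lambda$, and either $\inf\mu_n>0$ or $\mu_n\to0$.

In the first case $\lambda=1$ and $nv_n\to Dg\,I^{-1}Dg^\top$. The claim is then the classical local asymptotic minimax theorem [19, Theorem 8.11].

Suppose $\mu_n\to0$, and write $\|A\|=\sqrt{w(\theta_0,\lambda,A)}$. By duality there is $h\in\mathbb R^k$ such that $Dg(\theta_0)h=\|Dg(\theta_0)\|$ and $|Ah|\le\|A\|$ for all $A$. Fix $M>0$. For $|t|\le M$, put
$$\theta_t=\theta_0+t\varepsilon_nh,\qquad Y=\frac{T_n-g(\theta_0)}{\sqrt{v_n(\theta_0)}}.$$
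The normalized error at $\theta_t$ is $Y-t+o(1)$, uniformly in $t$.

Let $m(t)$ be the probability under $\theta_t$ of any event determined by $T_n$. By (4), Lemma 6 and Proposition 5(a),
$$|m'|\le(1+o(1))\big(U(m)+\mu_n/4\big)\le U(m)+o(1),$$
uniformly over events. Fix $0<c<M$ and $|t|\le M-c$. Integrating (9) for $u\mapsto m(t+u)$ over $[-c,c]$ gives
$$m(t+c)-m(t-c)\le2\Phi(c)-1+o(1).$$
For the event $\{Y\ge t\}$, this says that
$$P_{\theta_{t-c}}(Y\ge t)+P_{\theta_{t+c}}(Y<t)\ge2\Phi(-c)-o(1).$$
Integrating over $|t|\le M-c$,
$$\frac1{2M}\int_{-M}^MP_{\theta_t}(|Y-t|\ge c)\,dt\ge\Big(1-\frac cM\Big)P(|Z|\ge c)-o(1).$$
Integrate against $d\mathsf L(c)$, apply Fatou's lemma, and let $M\to\infty$. This proves Theorem 2(b). ∎

### 5.3 Attainment

We use a version of Le Cam's one-step estimator. Fix a compact set $\mathcal K\subset\Theta$ and $\eta\in(0,1/2)$. Below, the constants in $O(\cdot)$ may depend on $\mathcal K$ but not on $\eta$. The $o(1)$ terms are uniform on $\mathcal K$ for fixed $\eta$. In the HK setting, all added noise is omitted.

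**The pilot.** There is a finite vector $u$ of functions in $\mathcal F$, and a constant $c>0$, such that
$$|P_\theta u-P_{\theta'}u|\ge c|\theta-\theta'|\qquad(\theta,\theta'\in\mathcal K).$$
Indeed, surjectivity of $\dot P_\theta$ gives such a vector near each point, and a finite cover handles all sufficiently close pairs. The remaining pairs form a compact set. Each of them is separated by some function in $\mathcal F$, so finitely many further functions suffice.

Extend the inverse map $P_\theta u\mapsto\theta$ to a Lipschitz map $H$ on the whole Euclidean space. Let $\hat\theta$ be $H$ applied to the $\sqrt\eta\,\mu_n$-GDP Gaussian release of $\mathbb P_nu$. Then
$$\|\hat\theta-\theta\|_{L^4}=O(\varepsilon_n/\sqrt\eta).\tag{16}$$

**The influence functions.** For each $\theta\in\mathcal K$ and each permitted $\lambda$, choose a near-minimizer for $w(\theta,\lambda,Dg(\theta))$. By continuity, it remains nearly feasible and nearly optimal on a neighborhood of $(\theta,\lambda)$.

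Take a finite subcover, with functions $\psi^{(j)}$. In the private setting, let $\Sigma^{(j)}$ attain $\gamma(\psi^{(j)})$. Let $\omega_j\ge0$ be a subordinate smooth, compactly supported partition of unity, with $\sum\omega_j\le1$ everywhere. For $t\in\mathbb R^k$, put
$$\psi_t=\sum_j\omega_j(t,\lambda_n)\psi^{(j)},\qquad \Sigma_t=\sum_j\omega_j(t,\lambda_n)\Sigma^{(j)}.$$
By convexity, $\Sigma_t$ is admissible for $\psi_t$. Again by convexity, the choices can be made so that, for $\theta\in\mathcal K$,
$$|\dot P_\theta\psi_\theta-Dg(\theta)|\le\eta,\qquad \lambda_n\operatorname{Var}_\theta\psi_\theta+(1-\lambda_n)\operatorname{tr}\Sigma_\theta\le w(\theta,\lambda_n,Dg(\theta))+\eta.\tag{17}$$
In the HK setting, $P_\theta|D\psi_\theta|^2$ replaces $\operatorname{tr}\Sigma_\theta$.

**The estimator.** Multiply $g(t)$ and $m_j(t)=P_t\psi^{(j)}$ by a smooth cutoff equal to $1$ near $\mathcal K$, so that they become compactly supported $C^1$ functions on $\mathbb R^k$. Let $Y=(\mathbb P_n\psi^{(j)})_j$, and define
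$$G(t,y)=g(t)+\sum_j\omega_j(t,\lambda_n)\big(y_j-m_j(t)\big),\qquad T=G(\hat\theta,Y)+\frac{\Sigma_{\hat\theta}^{1/2}Z}{n\mu_n\sqrt{1-\eta}}.$$
In the private setting, $T$ is $\mu_n$-GDP by composition. In the HK setting, it is Lipschitz.

For $\theta\in\mathcal K$,
$$G(\theta,Y)=g(\theta)+(\mathbb P_n-P_\theta)\psi_\theta,\qquad |\partial_tG(\theta,E_\theta Y)|\le\eta.$$
The vector $Y$ is bounded. For bounded $y$, $\partial_tG$ is bounded and uniformly continuous, uniformly in $n$, and so is $t\mapsto\Sigma_t^{1/2}$. The mean value inequality, (16) and (17) therefore give
$$T-g(\theta)=(\mathbb P_n-P_\theta)\psi_\theta+\frac{\Sigma_\theta^{1/2}Z}{n\mu_n}+\mathrm{Rem},\qquad \|\mathrm{Rem}\|_{L^2}\le\big(O(\sqrt\eta)+o(1)\big)\varepsilon_n.\tag{18}$$

In the private setting, (14) and (17) show that the sum of the two leading terms has variance $v_n(\theta)+O(\eta)\varepsilon_n^2$. After division by $\varepsilon_n$, this sum is uniformly asymptotically Gaussian, because the $\psi_\theta$ are uniformly bounded.

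In the HK setting, almost everywhere,
$$D_{x_i}T=\tfrac1nD\psi_{\hat\theta}(X_i)+\partial_tG(\hat\theta,Y)\,D_{x_i}\hat\theta,\qquad |D_{x_i}\hat\theta|=O(1/n).$$
Hence $n\operatorname{Sen}_\theta(T)=P_\theta|D\psi_\theta|^2+O(\eta)+o(1)$. By (13) and (17), $\|\psi_\theta-\psi_\theta^*\|_\theta^2=O(\eta)$. Together with (18), this shows that the two rescaled risks are within $O(\sqrt\eta)+o(1)$ of $V_\lambda(\theta)$ and $S_\lambda(\theta)$.

Finally, exhaust $\Theta$ by compact sets $\mathcal K_j$, and choose $\eta_j$ so that all the $O(\cdot)$ errors on $\mathcal K_j$ are below $1/j$. Use the $j$th construction at sample size $n$, where $j=j(n)\to\infty$ sufficiently slowly. This proves Theorem 2(c) and completes the proof of Theorem 3. ∎

## 6. Proof of Theorem 4

We prove the lower bounds under zCDP and the upper bounds under GDP. In the lower bounds we may again take $T$ bounded.

Suppose that an estimator of $\theta\in\mathbb R^k$ satisfies $\operatorname{Var}_\theta T\ge\sigma^2(\operatorname{div}\chi)^2$. Let $\Pi$ be a compactly supported $C^1$ prior density, with $J=\int|\nabla\Pi|^2/\Pi$. Put $t=\int\operatorname{div}\chi\;\Pi$. Integration by parts gives $(t-k)^2\le J\int|\chi-\theta|^2\,\Pi$. So the Bayes risk is at least
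$$\sigma^2t^2+\frac{(t-k)^2}J\ge\frac{k^2}{\sigma^{-2}+J}.\tag{19}$$

### Parts (a) and (b): lower bounds

Use the prior $\prod_j\cos^2(\pi\theta_j/2)$ on $[-1,1]^d$, for which $J=\pi^2d$.

For (a), identity (4) and symmetry give
$$\operatorname{div}\chi=E[Z\cdot\psi(\theta+Z)]=\tfrac12E\big[Z\cdot(\psi(\theta+Z)-\psi(\theta-Z))\big].$$
The first expression gives $(\operatorname{div}\chi)^2\le d\operatorname{Var}\psi$. If $\Sigma$ attains $\gamma(\psi)$, the second gives
$$|\operatorname{div}\chi|\le\tfrac12E\sqrt{Z^\top\Sigma Z}\le\gamma(\psi)/2.$$
By Proposition 5(b), we can apply (19) with
$$\sigma^2=\frac1{1+C\mu}\Big(\frac1{nd}+\frac4{n^2\mu^2}\Big).$$
Since $\sigma^2J\to0$, the lower bound follows.

For (b), we use a mutual information bound, as in [14]. Let $Z_i=X_i-\theta$. The mutual information between $Z_i$ and $(T,X_{-i})$ is at most
$$E\,\mathrm{KL}(K_X\|K_{X^{i\to\bot}})\le\mu^2/2.$$
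A law with mean $m$ has Kullback–Leibler divergence at least $|m|^2/2$ from $N(0,I_d)$. Therefore $E\big|E[Z_i\mid T,X_{-i}]\big|^2\le\mu^2$.

Put $t_i=E[Z_i\cdot h_i(X_i)]$, so that $\sum t_i=\operatorname{div}\chi$ and $t_i^2\le d\operatorname{Var}h_i$. The variable $T-\chi-\sum_{j\ne i}h_j(X_j)$ is a function of $(T,X_{-i})$, and its expected inner product with $Z_i$ is $t_i$. By Cauchy–Schwarz,
$$t_i^2/\mu^2\le\operatorname{Var}T-\sum_{j\ne i}\operatorname{Var}h_j\le\operatorname{Var}T-\sum_{j\ne i}t_j^2/d.$$
Averaging over $i$ shows that (19) applies with
$$\sigma^2=\frac{n-1}{n^2d}+\frac1{n^2\mu^2}.$$
Again $\sigma^2J\to0$, and the lower bound follows.

### Parts (a) and (b): upper bounds

Let $v=d/n+d^2/(n\mu)^2$, so that $v=o(d)$. Fix a small $\eta>0$. On the first $\lceil\eta n\rceil$ records, release the coordinatewise mean signs by the $\mu$-GDP Gaussian mechanism. Clip each coordinate to the range of $2\Phi-1$ on $[-1,1]$, and invert that function. The resulting pilot $\hat\theta$ has error $h=\theta-\hat\theta$ with $E|h|^4=O_\eta(v^2)$.

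Let $\mathsf p$ be the projection onto the ball of radius $\rho=(1+2\eta)\sqrt d$. Using the other $n'$ records, set
$$T=\hat\theta+\mathbb P_{n'}\,\mathsf p(X-\hat\theta)+\frac{2\rho}{n'\mu}Z.$$
In case (b), blanks contribute zero, and the last term is halved. Each record enters only one stage, so $T$ is $\mu$-GDP.

Since $\mathsf p$ is 1-Lipschitz, the sampling variance given $\hat\theta$ is at most $d/n'$. The conditional bias is $E_Z(\mathsf p-\mathrm{id})(Z+h)$. The map $\mathsf p-\mathrm{id}$ is odd, 1-Lipschitz and zero on the ball. So the norm of the bias is at most
$$|h|\Big(P\big(|Z|>(1+\eta)\sqrt d\big)+\mathbf 1\{|h|>\eta\sqrt d\}\Big).$$
Its mean square is $o(v)+O_\eta(v^2/d)=o(v)$. Add the noise variance and let $\eta\to0$.

### Part (c): lower bound

Put $\sigma^2=2\pi/(n\mu)^2$. Define $M$ by $M^{2\beta+2}=(\beta+1)^2L^2/(\beta\sigma^2)$, and let $k=\lfloor M\rfloor$. The assumptions give $\mu\to0$, $M\to\infty$ and $M/n=o(R)$. Direct calculation gives
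$$R=\frac\beta{\beta+1}\sigma^2M^2=L^2M^{-2\beta}+\sigma^2\Big(\frac{\beta M}{\beta+1}\Big)^2.\tag{20}$$

Restrict the model to its first $k$ coefficients, and write $e=(e_1,\dots,e_k)$. The score is $Ze(X)$. Pair the records $(X,f(X)+Z)$ and $(X,f(X)-Z)$, as in (a), to get
$$|\operatorname{div}\chi|\le\tfrac12E|Z|\;E\sqrt{e(X)^\top\Sigma e(X)}\le\gamma(\psi)/\sqrt{2\pi}.$$
By Proposition 5(b), (19) applies with $\sigma^2/(1+C\mu)$ in place of $\sigma^2$.

Let $\Lambda=\sum_{j\le k}\kappa_j\sim M^{\beta+1}/(\beta+1)$. Let $\Pi_0$ be the centered product Gaussian density with variances $(1-\eta)L^2/(\kappa_j\Lambda)$. Under $\Pi_0$, the function $S(\theta)=\sum\kappa_j^2\theta_j^2/L^2$ has mean $1-\eta$ and variance at most $2\kappa_k/\Lambda\to0$.

Take $\Pi\propto\zeta(S)^2\Pi_0$, where $\zeta$ is smooth with values in $[0,1]$, equal to $1$ below $1-\eta/2$ and to $0$ above $1$. This prior is supported in the ellipsoid, where $|\nabla S|\le2\kappa_k/L$. Its normalizing constant tends to $1$. Hence
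$$\sqrt J=2\|\nabla\sqrt\Pi\|_2\le(1+o(1))\Big(\frac\Lambda{L\sqrt{1-\eta}}+O_\eta(\kappa_k)\Big).$$
Now $\kappa_k=o(\Lambda)$ and $\Lambda^2/L^2\sim1/(\beta\sigma^2)$. Letting $\eta\to0$ in (19) gives the lower bound $(1-o(1))R$.

### Part (c): upper bound

The ellipsoid is bounded in the periodic Sobolev space $H^\beta$, and hence in the supremum norm. By the chain rule, $u=2\Phi(f)-1=E[\operatorname{sign}Y\mid X]$ is also bounded in $H^\beta$.

On the first $\lceil\eta n\rceil$ records, estimate the first $k$ coefficients of $u$ by the empirical means of $e_j(X)\operatorname{sign}Y$. Gaussian noise of standard deviation $O_\eta(\sqrt k/(n\mu))$ per coefficient makes this release $\mu$-GDP. The approximation error of the resulting series is $O(M^{-\beta})$ in $L^2$ and $O(M^{1/2-\beta})$ in the supremum norm. Its stochastic error has pointwise fourth moment
$$O_\eta\big((M/n)^2+(M/n)^3+M^4/(n\mu)^4\big)=O_\eta(R^2).$$
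Clipping and inverting $2\Phi-1$ gives a pilot $\hat f$ with
$$E\|\hat f-f\|_4^4=O(M^{1-4\beta})+O_\eta(R^2)=o(R).\tag{21}$$

Take Pinsker's weights [20], $c_j=(1-\kappa_jM^{-\beta})_+$, and let $c=\sum c_j\sim\beta M/(\beta+1)$. Using the other $n'$ records, set
$$\hat\theta_j=c_j\Big(\langle\hat f,e_j\rangle+\sqrt{\pi/2}\;\mathbb P_{n'}\big[e_j(X)\operatorname{sign}(Y-\hat f(X))\big]\Big)+\frac{\sqrt{2\pi c\,c_j}}{n'\mu}Z_j.$$
Since $c_{2j}=c_{2j+1}$, we have $\sum c_je_j(x)^2=c$ for every $x$. After standardizing the noise, each record therefore contributes a vector of norm at most $\mu/2$. So the estimator is $\mu$-GDP.

Given $\hat f$, its total variance is at most $\sigma^2c^2(n/n')^2+O(M/n)$. Since $\sqrt{\pi/2}\,(2\Phi(t)-1)=t+O(t^2)$, the conditional mean of $\hat\theta_j$ is $c_j\langle f+\xi,e_j\rangle$, where $|\xi|\le C|\hat f-f|^2$. The norm of the conditional bias is thus at most
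$$LM^{-\beta}+C\|\hat f-f\|_4^2.$$
By (20) and (21), the risk is at most $(1+O(\eta)+o(1))R$, uniformly over the ellipsoid. Let $\eta\to0$. ∎
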